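# The Bishop–Jones theorem without hyperbolicity, and two conjectures at the critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Das, Simmons and Urbański proved that the radial limit set of a nonelementary semigroup of isometries of a Gromov hyperbolic space has Hausdorff dimension equal to the modified Poincaré exponent δ. We prove this in every metric space. We also construct a measure of dimension δ carried by rays that leave the orbit arbitrarily slowly. The Patterson–Sullivan measure cannot play this role: it can have dimension zero for a Fuchsian group of divergence type, which disproves a conjecture of Sullivan. Finally, we prove the conjecture of Das, Simmons and Urbański on exact dimensionality for geometrically finite groups.

## 1. Introduction

### Known results

Bishop and Jones [BJ] proved that the radial and uniformly radial limit sets of a nonelementary Kleinian group have Hausdorff dimension equal to the critical exponent. After work of Paulin [Pa], Das, Simmons and Urbański [DSU, Theorem 1.2.3] proved this for every nonelementary semigroup of isometries of a Gromov hyperbolic space, using their modified exponent δ. They also found Ahlfors $s$-regular sets of uniformly radial points for all $0<s<\delta$.

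There are several later refinements for proper actions of groups.

- Cavallucci [Ca] proved that the ergodic limit set in a proper hyperbolic space has packing dimension δ. He notes that his argument does not cover all points whose successive return times have ratio tending to 1.
- Mj and Yang [MY] proved that the Myrberg limit set has dimension δ. Choi [Ch] proved this for the sublinearly conical Myrberg points of a Kleinian group.
- Beyond hyperbolic spaces, the dimension of the Floyd boundary was computed by Potyagailo and Yang [PY] for relatively hyperbolic groups, and in [MY] for finitely generated groups with nontrivial Floyd boundary. Yang [Ya] constructed free subsemigroups of almost maximal growth for proper actions with contracting elements.

### Setting

Let $(X,d)$ be **any** metric space and fix $o\in X$. Let $G$ be a semigroup of bijective isometries containing the identity. Write
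$$|x|=d(o,x),\qquad (x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big),\qquad (x|y)=(x|y)_o .$$
For an isometry $g$ put $g^+=go$, $g^-=g^{-1}o$ and $|g|=|go|$.

As in [DSU], the *modified Poincaré exponent* $\delta\in[0,\infty]$ is the infimum of the $s\ge0$ such that $\sum_{x\in S}e^{-s|x|}<\infty$ for some $r>0$ and some maximal $r$-separated set $S\subset Go$. For a metrically proper group action it is the usual critical exponent. The visual parameter $b>1$ of [DSU] is absorbed by replacing $d$ with $(\log b)d$.

Define
$$\rho(x,y)=e^{-(x|y)},\qquad D(x,y)=\inf\Big\{\sum_{i<n}\rho(z_i,z_{i+1}) : n\ge1,\ z_0=x,\ z_n=y\Big\}.$$
Let $\partial X$ be the metric space of $D$-Cauchy sequences, two being identified if their limiting distance is zero. The limit set $\Lambda$ consists of the points represented by sequences in $Go$. If $X$ is hyperbolic and $b$ is close to 1, then $D\asymp\rho$, and $\partial X$ is the Gromov boundary with a visual metric [DSU, §3.6].

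A *$\sigma$-ray* is a sequence $(x_n)_{n\ge0}$ in $Go$ with $x_0=o$, $|x_n|\to\infty$, and
$$\limsup_{m\to\infty}\,(o|x_m)_{x_n}\le\sigma\quad\text{for every }n.$$
Let $\Omega_r$ be the set of all $\sigma$-rays, for all $\sigma$. Let $\Omega_{sub}$ consist of the rays with $|x_{n+1}|/|x_n|\to1$, and $\Omega_{ur}$ of those with $\sup_n d(x_n,x_{n+1})<\infty$. Then $\Omega_{ur}\subset\Omega_{sub}\subset\Omega_r$.

Rays are $D$-Cauchy, since $(x_n|x_m)=|x_n|-(o|x_m)_{x_n}$. The images of $\Omega_r$ and $\Omega_{ur}$ in $\partial X$ are the *radial* and *uniformly radial limit sets* $\Lambda_r$ and $\Lambda_{ur}$. In the hyperbolic case these are the sets of [DSU].

Let $\Delta$ be either $D$ or $\rho$. Extend it to rays by $\Delta((x_m),(y_n))=\limsup_{m,n}\Delta(x_m,y_n)$. Hausdorff and upper box dimensions are defined as usual, using covers by sets of small $\Delta$-diameter; this needs no triangle inequality. Packing dimension is the countable stabilization of upper box dimension. For $\Delta=D$ these are the ordinary dimensions of the images in $\partial X$.

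Some nondegeneracy is needed, since a parabolic group can have $\delta>0$ and no rays. Given $R>0$, define a metric $p:X\times X\to[0,\infty]$ as follows, for $x\ne y$.

- If $\Delta=D$, put $p(x,y)=e^RD(x,y)$.
- If $\Delta=\rho$, let $p(x,y)$ be the least $n$ for which there is a chain $x=z_0,\dots,z_n=y$ with all $(z_i|z_{i+1})>R$.

Our hypothesis involves only three elements of $G$.

> **(N)** There are $R>0$ and $g_1,g_2,g_3\in G$ with $|g_i|>2R$ and $p(g_i^+,g_j^+)>20$ for $i\neq j$.

We write **(N⁺)** if, in addition, $p(g_i^-,g_j^-)>20$ for $i\ne j$.

### New results

**Theorem A.** *Let $X$ be any metric space, let $\Delta\in\{D,\rho\}$, and assume (N).*

**(a)** $\dim_H\Omega_r=\dim_H\Omega_{ur}=\dim_P\Omega_{sub}=\delta$.

**(b)** *For each $0<s<\delta$, some set of $R$-rays with uniformly bounded steps is bi-Lipschitz equivalent to $\{0,1\}^{\mathbb N}$ with the metric $2^{-k/s}$, where $k$ is the length of the common prefix. In particular this set is Ahlfors $s$-regular.*

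**(c)** *Let $\varphi(t)\to\infty$ arbitrarily slowly. There is a compact set $J\subset\Omega_{sub}$ of $R$-rays, satisfying $d(x_n,x_{n+1})\le\varphi(|x_n|)$ for all large $n$, and a probability measure $\nu$ on $J$ such that*
$$\nu(E)\le C_s(\operatorname{diam}E)^s\qquad\text{for all Borel }E\subset J\text{ and all }0<s<\delta .$$
*In particular $\dim_HJ=\dim_PJ=\delta$.*

**(d)** *If $G$ is countable and (N⁺) holds, $J$ can be chosen so that each of its rays has a step $(x_n,x_{n+1})=(\gamma o,\gamma co)$, with $\gamma\in G$, for every $c\in G$ with $|c|>2R$. If moreover $G$ is a group and $\Delta=D$, the endpoints of these rays are Myrberg points.*

Here $\xi$ is a *Myrberg point* if the $G$-orbit of $(o,\xi)$ accumulates at every pair of distinct points of $\Lambda$.

For $\Delta=D$, condition (N) holds whenever $\#\Lambda\ge3$ (see §2). Hence:

**Corollary.** *For every semigroup of isometries of every metric space with $\#\Lambda\ge3$,*
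$$\dim_H\Lambda_r=\dim_H\Lambda_{ur}=\delta,$$
*and $\Lambda_{ur}$ contains Ahlfors $s$-regular sets for all $0<s<\delta$.*

Thus [DSU, Theorem 1.2.3] holds without hyperbolicity and without any restriction on $b$. Parts (a), (c) and (d) extend the packing and Myrberg refinements above, with no properness assumption. The case $\Delta=\rho$ applies even when $\partial X$ collapses to a point. For example, it covers groups with independent rank-one elements on proper CAT(0) spaces, and nonelementary subgroups of mapping class groups acting on Teichmüller space.

For a group of divergence type, one might hope to obtain a measure of dimension δ with sublinear escape by taking the Patterson–Sullivan measure $\mu$. Let $\xi_t$ be the point at distance $t$ along the geodesic from $o$ to $\xi$. Sullivan [Su, after Corollary 19] conjectured that $d(\xi_t,Go)/t\to0$ for $\mu$-almost every $\xi$, for every Kleinian group of divergence type. This is known when the Bowen–Margulis measure is finite, and is recorded as a conjecture in [FM, §6] and [MY, §1.2]. It is false.

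**Theorem B.** *There is a Fuchsian group $G$ of divergence type, with $0<\delta<1$, whose Patterson–Sullivan measure $\mu$ is carried by a set of Hausdorff dimension zero. For $\mu$-almost every $\xi$,*
$$\limsup_{t\to\infty}d(\xi_t,Go)/t=1 .$$

For geometrically finite groups we can say exactly when $\mu$ has dimension δ. We use the setting of [DSU, §17.5]: $X$ is regularly geodesic and strongly hyperbolic (for example, complete CAT(−1)), and $G$ is a nonelementary geometrically finite group of divergence type with $\delta<\infty$. Let $Z$ be a set of representatives of the finitely many orbits of parabolic points.

**Theorem C.** *In this setting, $\mu$ is exact dimensional if and only if*
$$\sum_{h\in G_\zeta}|h|\,e^{-\delta|h|}<\infty\quad\text{for every }\zeta\in Z. \tag{1}$$
*If (1) holds then $\dim_H\mu=\delta$. Otherwise $\dim_H\mu=0$.*

Sufficiency is [DSU, Theorem 17.5.9]. Necessity was known for pure Schottky products on $\mathbb R$-trees, and is conjectured in the last problem of [DSU, Appendix A]. For pinched negatively curved manifolds, (1) is equivalent to finiteness of the Bowen–Margulis measure [DOP].

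**Sources of ideas.** Building a large tree inside an orbit goes back to [BJ]. The free-semigroup form of this construction follows [Ya], and the use of successive alphabets joined by bridges follows [MY]. Condition (N) for $\rho$ is a finite version of separation in Karlsson's star distance [Ka2]. The proof of Theorem C adapts Erickson's renewal estimate [Er].

## 2. When the hypothesis holds

**Three limit points.** Suppose $\Lambda$ contains three points at mutual distance greater than $20e^{-R}$. Since $D(x,y)\ge e^{-|x|}$, norms tend to infinity along $D$-Cauchy sequences. Orbit points close to the three limit points therefore give (N) for $D$. Condition (N) for $D$ implies (N) for $\rho$, directly from the definitions. Likewise, high powers of three loxodromic elements with pairwise disjoint fixed point sets give (N⁺).

**Floyd boundaries.** On a graph, $D$ is bi-Lipschitz to the Floyd metric with parameter $1/b$. Indeed, an edge $xy$ has Floyd length comparable to $\rho(x,y)$, and a geodesic $[x,y]$ has Floyd length $O(\rho(x,y))$. A finitely generated group with nontrivial Floyd boundary acts on it as a nonelementary convergence group [Ka1], so it satisfies (N⁺).

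**Contracting elements.** Let $X$ be geodesic, let $g$ be strongly contracting, and let $\pi$ be a nearest-point projection to the quasi-geodesic $\langle g\rangle o$. There is then a constant $C$ such that, whenever $d(\pi x,\pi y)>C$, every geodesic $[x,y]$ passes within $C$ of $\pi y$. Since $(x|y)\le d(o,[x,y])$,
$$(x|y)>R\ \Longrightarrow\ |\pi y|\ge\min(|\pi x|,R)-C .$$
So for $\Delta=\rho$ and large $n$, every $y$ with $p(g^{\pm n}o,y)\le20$ satisfies $|\pi y|\ge R-20C$. Independent contracting elements have axes with bounded projections to each other. Taking $R$ large, high powers of three pairwise independent strongly contracting elements therefore give (N⁺) for $\rho$.

## 3. Ping-pong without hyperbolicity

Fix $\Delta$ and the data in (N). For $x,y\in X$ and every isometry $g$:

- **(P1)** If $(x|y)>R$ then $p(x,y)\le1$.
- **(P2)** If $p(x,y)>1$ then $\Delta(x,y)\ge e^{-R}$.
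- **(P3)** $\Delta(gx,gy)\ge e^{-|g|}\Delta(x,y)$, and $\Delta\le\rho$.

The first two are immediate. The third follows from $(gx|gy)\le(x|y)+|g|$, applied to each link of a chain when $\Delta=D$.

Call an isometry $g$ *long* if $|g|>2R$.

**Lemma 1.** *If $g$ is long and $p(g^-,x)>1$, then $p(gx,g^+)\le1$ and $|gx|\ge|g|+|x|-2R$.*

*Proof.* By (P1), $(g^-|x)\le R$. Now use the identities
$$|gx|=|g|+|x|-2(g^-|x),\qquad (g^+|gx)=|g|-(g^-|x),$$
and apply (P1) again. ∎

A word $(a_1,\dots,a_n)$ of long isometries is *admissible* if $p(a_i^-,a_{i+1}^+)>3$ for all $i<n$.

**Lemma 2.** *The product $w$ of an admissible word is long, and satisfies $p(w^+,a_1^+)\le1$ and $p(w^-,a_n^-)\le1$. If $w=uv$ is obtained by cutting the word in two, then $|w|\ge|u|+|v|-2R$.*

*Proof.* By induction, $v=a_2\cdots a_n$ is long and $p(a_1^-,v^+)>2$. Lemma 1 shows that $w$ is long and $p(w^+,a_1^+)\le1$. The inverse word is also admissible, which gives the statement about $w^-$. For any cut we now have $p(u^-,v^+)>1$, and Lemma 1 applies. ∎

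Consequently, for an infinite admissible word, the points $x_n=a_1\cdots a_no$ satisfy
$$|x_n|-|x_{n-1}|\ge|a_n|-2R>0,\qquad (x_l|x_m)_{x_n}\le R\quad(l\le n\le m). \tag{2}$$
They form an $R$-ray if $|x_n|\to\infty$.

**Lemma 3.** *There are long $h,f\in G$ with*
$$p(h^-,h^+)>8,\qquad p(f^-,h^+)>8,\qquad p(h^+,f^+)>19 .$$

*Proof.* Draw an arrow $i\to j$ if $p(g_i^-,g_j^+)>10$. By (N), at least two arrows leave each $i\in\{1,2,3\}$.

If there are no loops, then $1\to2$ and $2\to1$. Take $h=g_1g_2$ and $f=g_2$, and use Lemma 2.

If exactly one vertex has a loop, both other vertices have an arrow to it. If two vertices have loops, the third has an arrow to one of them. In either case there are $i\ne j$ with $i\to i$ and $j\to i$. Take $h=g_i$ and $f=g_j$. ∎

Fix $h$ and $f$. Call $a\in G$ *good* if it is long, $p(a^+,h^+)\le2$ and $p(a^-,h^+)>6$. An *alphabet of length $\ell$* is a nonempty finite set $A$ of good elements such that
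$$\ell-1<|a|\le\ell\quad(a\in A),\qquad d(ao,a'o)>2R+1\quad(a\neq a').$$

**Lemma 4.** *For every $0\le s<\delta$ there is an alphabet $A$, of some length $\ell$, with $\#A>e^{s\ell}$.*

*Proof.* Put $\theta=|h|-2R>0$ and $K=\max(|h|,|f|)$. Fix an integer $m$ with $m\theta>2R$. We first turn an arbitrary $g\in G$ into a good element. Write $x=go$.

If $j\ge1$ and $p(h^jx,h^-)\le1$, then $p(h^jx,h^+)>1$. By (P1),
$$|h^{j-1}x|=d(h^+,h^jx)\ge|h^jx|+\theta .$$
Hence there is a least $k\ge0$ with $p(h^kx,h^-)>1$, and it satisfies
$$k\le1+|x|/\theta,\qquad |h^kx|\le|x|+K .$$
Apply Lemma 1 to $h$ a total of $m$ times, which is allowed because $p(h^-,h^+)>8$. It follows that $g'=h^{k+m}g$ is long and $p(g'^+,h^+)\le1$.

Choose $u\in\{h,f\}$ with $p(g'^-,u^+)>3$. By Lemmas 2 and 3, the element $\hat g=g'u$ is good. Also $|\hat g|\le|x|+(m+2)K$.

Now fix $t\in(s,\delta)$ and a maximal $(2R+2K+2)$-separated set $S\subset Go$. By the definition of δ, for arbitrarily large $n$ there is a finite set of at least $e^{tn}$ points of $S$ of norm at most $n$. Choose one $g$ for each of these points.

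The triple $(k,u,\lceil|\hat g|\rceil)$ takes $O(n^2)$ values, so it is constant for at least $c\,n^{-2}e^{tn}$ of these $g$. Let $A$ consist of the corresponding $\hat g$. Each $\hat go$ is within $K$ of $h^{k+m}go$, so these points are $(2R+2)$-separated. Thus $A$ is an alphabet of length $\ell\le n+O(1)$, and $\#A>e^{s\ell}$ for large $n$. ∎

The next lemma replaces the usual hyperbolic argument that separated orbit points have disjoint shadows.

**Lemma 5.** *Let $a\ne a'$ belong to an alphabet of length $\ell$. If $p(x,h^+)\le3$ and $p(x',h^+)\le3$, then for every isometry $w$,*
$$\Delta(wax,wa'x')\ge e^{-|w|-\ell-R}.$$

*Proof.* Put $z=a^{-1}a'$, so that $|z|>2R+1$. Then
$$(a^-|z^+)=\tfrac12\big(|a|+|z|-|a'|\big)>R,$$
so $p(z^+,a^-)\le1$. Symmetrically, $p(z^-,a'^-)\le1$.

It follows that $p(z^-,x')>6-3-1>1$. Lemma 1 gives $p(zx',z^+)\le1$, and hence $p(zx',a^-)\le2$. Therefore $p(x,zx')>6-3-2=1$. Apply (P2), and then (P3) with the isometry $wa$. ∎

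## 4. Proof of Theorem A

### Upper bounds

Let $O(x,\sigma)$ be the set of rays $(y_m)$ with $\limsup_m(o|y_m)_x\le\sigma$. If $(o|y)_x\le\sigma$ and $(o|z)_x\le\sigma$, then
$$|y|+|z|\ge 2|x|+d(x,y)+d(x,z)-4\sigma ,$$
so $(y|z)\ge|x|-2\sigma$. Hence
$$\operatorname{diam}O(x,\sigma)\le e^{2\sigma-|x|}. \tag{3}$$

Assume $\delta<\infty$ and fix $s>\delta$. Choose a maximal $r$-separated set $S\subset Go$ with $\sum_Se^{-s|x|}<\infty$. If $x\in S$ is within $r$ of a term of a $\sigma$-ray, that ray lies in $O(x,\sigma+r)$. So for each $N$, the sets $O(x,\sigma+r)$ with $x\in S$ and $|x|\ge N$ cover all $\sigma$-rays. By (3), the $\sigma$-rays have zero $s$-dimensional Hausdorff measure. Taking the union over integers $\sigma$ gives $\dim_H\Omega_r\le\delta$.

Fix $\varepsilon>0$. For integers $\sigma$ and $t_0$, consider the $\sigma$-rays that have a term of norm in $[t,(1+\varepsilon)t]$ for every $t\ge t_0$. These countably many sets cover $\Omega_{sub}$. For each large $t$, any one of them is covered by the $O(x,\sigma+r)$ with $x\in S$ and $t-r\le|x|\le(1+\varepsilon)t+r$. This cover has $O(e^{s(1+\varepsilon)t})$ members, each of diameter $O(e^{-t})$. Thus $\dim_P\Omega_{sub}\le s(1+\varepsilon)$, and so $\dim_P\Omega_{sub}\le\delta$.

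The lower bounds in (a) will follow from (b).

### Coding

A *block* is an admissible word in $G$ whose first letter $a$ satisfies $p(a^+,h^+)\le2$ and whose last letter $a'$ satisfies $p(a'^-,h^+)>6$. Good elements, including $h$, are one-letter blocks. Every concatenation of blocks is admissible. By Lemma 2, the product $v$ of any nonempty initial subword of such a concatenation satisfies $p(v^+,h^+)\le3$.

Suppose two infinite concatenations of blocks define rays $\xi$ and $\xi'$. Suppose they share initial blocks with product $w$, and continue with distinct letters of an alphabet of length $\ell$. Lemma 5, together with (2) and (3), gives
$$e^{-|w|-\ell-R}\le\Delta(\xi,\xi')\le e^{2R-|w|}. \tag{4}$$

### Proof of (b)

Take $A$ and $\ell$ from Lemma 4. By (2), appending a letter to a word in $A$ increases its norm by at most $\ell$ and by at least a fixed positive amount. Since $\#A>e^{s\ell}$, we can choose a large power of two $M$ such that
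$$T=\frac{\log M}{s},\qquad q=\lfloor T/\ell\rfloor-1\qquad\text{satisfy}\qquad(\#A)^q\ge M .$$

We construct words $w_\alpha$ in $A$, for $\alpha\in\{1,\dots,M\}^k$, with
$$kT\le|w_\alpha|<kT+\ell .$$
Start with the empty word. Given $w_\alpha$, extend it in $M$ distinct ways by $q$ letters. The resulting norms are less than $(k+1)T$. Extend each further until its norm first reaches $(k+1)T$. These are the words $w_{\alpha1},\dots,w_{\alpha M}$.

Each element of $\{1,\dots,M\}^{\mathbb N}$ now defines an $R$-ray with steps at most $\ell$. If two elements have common prefix of length $k$, the longest common prefix $w$ of their words has $kT\le|w|<(k+1)T$. By (4), their rays are at distance comparable to $e^{-kT}=M^{-k/s}$. Writing digits in base two proves (b), and hence (a).

### Proof of (c)

We may assume $\varphi(t)\le\sqrt t$ for large $t$. Choose nondecreasing $s_j\to\delta$, with $s_j\ge 0$, and alphabets $A_j$ of lengths $\ell_j$ with $\#A_j\ge e^{s_j\ell_j}$. If $\delta=0$, take $A_j=\{h\}$. Put $\theta_j=\min_{a\in A_j}|a|-2R>0$.

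Let $\beta_1,\beta_2,\dots$ be any blocks, and let $\lambda_j$ be the sum of the norms of the letters of $\beta_j$. Choose integers $N_j$ inductively, so large that $N_j\theta_j\ge j$ and
$$N_j\ell_j\ge j\Big(\sum_{i<j}(N_i\ell_i+\lambda_i)+\lambda_j+\ell_{j+1}\Big), \tag{5}$$
$$\varphi(t)\ge\lambda_j+\ell_{j+1}\quad\text{for all }t\ge N_j\theta_j. \tag{6}$$

Let $B_1,B_2,\dots$ be the sequence of sets
$$\underbrace{A_1,\dots,A_1}_{N_1},\ \{\beta_1\},\ \underbrace{A_2,\dots,A_2}_{N_2},\ \{\beta_2\},\ \dots$$
By (2), each element of $\prod_nB_n$ defines an $R$-ray, whose terms are the partial products taken letter by letter. Let $J$ be the set of these rays. By (4) the coding is a homeomorphism, so $J$ is compact. Let $\nu$ be the image of the product of the uniform measures.

After the last copy of $A_j$, all terms of a ray have norm at least $N_j\theta_j$. So (6) gives the required bound on the steps, and $J\subset\Omega_{sub}$.

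Give $A_j$ the cost $\ell_j$ and $\{\beta_j\}$ the cost $\lambda_j$. Let $L_n$ be the total cost of $B_1,\dots,B_n$. Suppose that $B_{n+1}$ is $\{\beta_j\}$ or one of the copies of $A_{j+1}$, and that $q\ge0$ of these copies precede it. By (5),
$$L_{n+1}\le(1+1/j)(N_j\ell_j+q\ell_{j+1}),\qquad\text{while}\qquad \prod_{i\le n}\#B_i\ge e^{s_j(N_j\ell_j+q\ell_{j+1})}.$$
Thus, for $0<s<\delta$, every cylinder of depth $n$ has measure at most $C'_se^{-sL_{n+1}}$. In particular points have measure zero.

If $E\subset J$ has at least two points, let $n$ be the depth of the smallest cylinder containing it. By (4), $\operatorname{diam}E\ge e^{-L_{n+1}-R}$. Hence $\nu(E)\le C_s(\operatorname{diam}E)^s$. The mass distribution principle and (a) give $\dim_HJ=\dim_PJ=\delta$.

### Proof of (d)

Let $c\in G$ be long. By (N⁺), at least two indices $i$ satisfy $p(h^-,g_i^+)>10$, and at least two satisfy $p(g_i^-,c^+)>10$. Choose $i$ satisfying both, and choose $u\in\{h,f\}$ with $p(c^-,u^+)>3$. Then $(h,g_i,c,u)$ is a block. In the proof of (c), let $\beta_j$ run through these blocks, one for each long $c$. This proves the first assertion.

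Now let $G$ be a group, let $\Delta=D$, and let $\xi$ be the endpoint of a ray in $J$. Take $u_k,v_k\in G$ such that $u_ko$ and $v_ko$ converge to distinct points $\alpha,\alpha'\in\Lambda$. Then $(u_ko|v_ko)\le C$ for large $k$, so $u_k^{-1}v_k$ is long. Some translate of the ray, by an element $\gamma_k\in G$, therefore has $u_ko$ and $v_ko$ as consecutive terms.

Put $z=\gamma_ko$. By (2),
$$|z|\ge d(z,v_ko)-|v_k|\ge d(z,u_ko)+|u_k|-2R-2C .$$
So $(z|u_ko)\ge|u_k|-R-C$. In the same way, $(y|v_ko)\ge|v_k|-R-C$ for all later terms $y$ of the translated ray. Hence $\gamma_k(o,\xi)\to(\alpha,\alpha')$. ∎

## 5. Proof of Theorem B

Work in the unit disc with $o=0$. A probability measure $\mu$ on $S^1$ is *$s$-conformal* for $\Gamma$ if $\mu(\gamma E)=\int_E|\gamma'|^s\,d\mu$ for all $\gamma\in\Gamma$ and all Borel $E$. By a *Schottky group* we mean a nonelementary free convex cocompact Fuchsian group. We use these classical facts about nonelementary Fuchsian groups [Su, Ni].

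- **(F1)** There is no $s$-conformal measure for $s<\delta(\Gamma)$. For $s>\delta(\Gamma)$, every $s$-conformal measure gives zero mass to $\Lambda_r(\Gamma)$.
- **(F2)** A group of divergence type has exactly one $\delta(\Gamma)$-conformal measure. This is its Patterson–Sullivan measure, and it is carried by $\Lambda(\Gamma)$.
- **(F3)** A Schottky group is of divergence type and has $\Lambda=\Lambda_r\ne S^1$. The exponents of Schottky groups take every value in $(0,1)$; symmetric pairs of pants already do so [Mc].

We need a standard quantitative form of Klein combination.

**Lemma 6.** *Let $\Gamma,H$ be Schottky groups, let $I\subset S^1\setminus\Lambda(\Gamma)$ be an open arc, and let $s>\max(\delta(\Gamma),\delta(H))$. Then $\Gamma$ and some conjugate of $H$ generate a Schottky group $\Gamma'$ with*
$$\delta(\Gamma')\le s,\qquad \Lambda(\Gamma')\subset\Lambda(\Gamma)\cup\Gamma I .$$

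*Proof.* Choose a closed half-plane $P$, with ideal boundary in $I$, whose $\Gamma$-translates have pairwise disjoint closures in the closed disc. Since the closure of $P$ avoids $\Lambda(\Gamma)$, we have $d(P,\gamma P)=|\gamma|+O(1)$. Choose $Q$ similarly for $H$. The sums
$$\alpha=\sum_{\gamma\in\Gamma}e^{-s\,d(P,\gamma P)},\qquad\beta=\sum_{h\in H}e^{-s\,d(Q,hQ)}$$
are finite.

Conjugate $H$, moving $Q$ with it, so that the complements of $P$ and $Q$ are at distance $L>0$. This does not change $\beta$. Let $w=\gamma_0h_1\gamma_1\cdots h_n\gamma_n$ be a reduced word, in which only $\gamma_0$ and $\gamma_n$ may be trivial. Consider the geodesics
$$\partial P,\ \gamma_0\partial P,\ \gamma_0\partial Q,\ \gamma_0h_1\partial Q,\ \gamma_0h_1\partial P,\ \dots,\ w\partial P,$$
with repetitions omitted. Each separates its two neighbours. So for $x\in\partial P$,
$$d(x,wx)\ge\sum_{i=0}^nd(P,\gamma_iP)+\sum_{i=1}^n\big(d(Q,h_iQ)+2L\big).$$
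The right side is at least a positive constant times the word length of $w$ in $\Gamma*H$. Thus $\Gamma'\cong\Gamma*H$ is discrete, free and convex cocompact. Its Poincaré series at $s$, based at $x$, is at most $\sum_n\alpha^{n+1}(\beta e^{-2sL})^n$, which is finite for large $L$.

Finally, $wx\in\gamma_0P$. So $\Gamma'x\subset\Gamma P$, and this set accumulates only on $\Lambda(\Gamma)\cup\Gamma I$. ∎

**The construction.** We build Schottky groups $\Gamma_1\subset\Gamma_2\subset\cdots$, with exponents $\delta_k$ and Patterson–Sullivan measures $\mu_k$, and decreasing numbers $b_k\in(\delta_k,1)$. Choose $\Gamma_1$ and $b_1$ arbitrarily.

Given $\Gamma_k$ and $b_k$, choose a Schottky group $H$ with $\delta_k<\delta(H)<b_k$. Choose a closed arc $I_0$ disjoint from $\Lambda(\Gamma_k)$. On $I_0$ we have $|\gamma'|=O(e^{-|\gamma|})$ for $\gamma\in\Gamma_k$. So there is a finite set $F\subset\Gamma_k$ with
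$$\sum_{\gamma\in\Gamma_k\setminus F}\ \sup_{I_0}|\gamma'|^{\delta(H)}<2^{-k}. \tag{7}$$
Having fixed $F$, choose an open arc $I\subset I_0$ so short that
$$\sum_{\gamma\in F}(\operatorname{diam}\gamma I)^{1/k}<2^{-k}. \tag{8}$$
Put $E_k=\bigcup_{\gamma\in F}\gamma I$.

Lemma 6 gives $\Gamma_{k+1}$ with $\delta(H)\le\delta_{k+1}<b_k$ and $\Lambda(\Gamma_{k+1})\subset\Lambda(\Gamma_k)\cup\Gamma_kI$. By (F1) and (F3), $\mu_{k+1}(\Lambda(\Gamma_k))=0$. Conformality and (7) then give
$$\mu_{k+1}(E_k)>1-2^{-k}.$$

Choose $b_{k+1}\in(\delta_{k+1},b_k)$ so close to $\delta_{k+1}$ that:

1. $\sum_{\gamma\in\Gamma_{k+1}}e^{-b_{k+1}|\gamma|}>k$.
2. Every $s$-conformal measure for $\Gamma_{k+1}$ with $s\in[\delta_{k+1},b_{k+1}]$ gives $E_k$ mass greater than $1-2^{-k}$.

The first is possible because $\Gamma_{k+1}$ is of divergence type. If the second were impossible, a weak limit of counterexamples would be $\delta_{k+1}$-conformal and would give the open set $E_k$ mass at most $1-2^{-k}$. By (F2) this limit is $\mu_{k+1}$, a contradiction.

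**The limit group.** Let $G=\bigcup_k\Gamma_k$. It is nonelementary and has no elliptic elements, so it is discrete [Be, Theorem 8.3.1]. A weak limit of the $\mu_k$ is $(\lim\delta_k)$-conformal for $G$. By (F1), the exponent of $G$ is therefore $\delta=\lim\delta_k$. In particular $\delta\in[\delta_{k+1},b_{k+1}]$ for every $k$.

By property 1, $G$ is of divergence type. By property 2, its Patterson–Sullivan measure satisfies $\mu(E_k)>1-2^{-k}$. Hence $E=\limsup_kE_k$ has full measure, and $\dim_HE=0$ by (8).

**Escape rate.** Let $go$ be an orbit point nearest to $\xi_t$. The derivative $|(g^{-1})'|$ is the Poisson kernel at $go$. By Harnack's inequality, it is at least $c\,e^{t-d(\xi_t,Go)}$ on $B(\xi,e^{-t})$. Conformality gives
$$\mu\big(B(\xi,e^{-t})\big)\le C\,e^{-\delta(t-d(\xi_t,Go))}.$$
Suppose that, for some $\varepsilon>0$ and $t_0$, a set of positive measure satisfied $d(\xi_t,Go)\le(1-\varepsilon)t$ for all $t\ge t_0$. By the mass distribution principle, its intersection with $E$ would have dimension at least $\varepsilon\delta>0$, which is impossible. Since $d(\xi_t,Go)\le t$ always, the upper limit equals 1 almost everywhere. ∎

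## 6. Proof of Theorem C

If (1) holds, then $\mu$ is exact dimensional of dimension δ by [DSU, Theorem 17.5.9]. Assume that (1) fails. We use the following results, all valid in the present setting.

- **(G1)** The measure $\mu$ gives no mass to parabolic points, and $\sum_{h\in G_\zeta}e^{-\delta|h|}<\infty$. For large $\sigma$ we have $\mu\{\xi:(o|\xi)_{go}\le\sigma\}\le C_\sigma e^{-\delta|g|}$. See [DSU, §17.1, Lemma 17.3.1 and Lemma 15.4.1].

- **(G2)** There are open horoballs $H_\zeta$ centred at the points $\zeta\in Z$, with $G$-translates disjoint and avoiding $o$, and a constant $\sigma$, with the following properties for all $\xi\in\Lambda$. If $\xi_t$ is outside all the translates, it is within $\sigma$ of $Go$. If $\xi_t\in\partial(gH_\zeta)$, it is within $\sigma$ of $gG_\zeta o$. See [DSU, Lemma 12.3.6 and §12.4].

- **(G3)** Suppose that for some $\zeta\in Z$ the series
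$$\Sigma(\zeta,\kappa)=\sum_{g\in G}e^{-\delta|g|}\sum_{h\in G_\zeta,\ |h|\ge2\kappa|g|}e^{-\delta|h|}$$
diverges for every $\kappa>0$. Then $\mu$ is carried by the $\zeta$-Liouville points, which form a set of Hausdorff dimension zero. See [DSU, Theorems 17.5.5(iii) and 17.5.6], which rest on [FSU].

- **(G4)** If $\mu$ is exact dimensional, its dimension is $\delta>0$ [DSU, Observation 17.5.4].

It therefore suffices to verify the hypothesis of (G3). Let $\mathcal P$ be the disjoint union of the groups $G_\zeta$, $\zeta\in Z$. Put $l_h=1+|h|$ and
$$U(T)=\sum_{g\in G,\ |g|\le T}e^{-\delta|g|},\qquad m(T)=\sum_{h\in\mathcal P}e^{-\delta|h|}\min(l_h,T).$$
By (G1), $m(T)$ is finite. The function $m$ is nondecreasing and $m(T)/T$ is nonincreasing. Since (1) fails, $m(T)\to\infty$.

**Step 1: $U(T)\ge cT/m(T)$ for large $T$.**

Let $\xi\in\Lambda$ be nonparabolic and let $t\ge0$. We claim that there are $g\in G$ and $h\in\mathcal P$ with
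$$|g|-\sigma\le t\le|g|+|h|+3\sigma,\qquad|gh|\ge|g|+|h|-4\sigma,\qquad(o|\xi)_{gho}\le\sigma. \tag{9}$$

If $\xi_t$ is outside the horoballs, take $go$ within $\sigma$ of it and $h=\mathrm{id}$. Otherwise, let $t_1<t<t_2$ be the times at which the geodesic enters and leaves the horoball containing $\xi_t$. Here $t_2<\infty$ because $\xi$ is not parabolic. By (G2), there are $g\in G$ and $h\in\mathcal P$ with
$$d(\xi_{t_1},go)\le\sigma,\qquad d(\xi_{t_2},gho)\le\sigma .$$
Then $|h|$ differs from $t_2-t_1$ by at most $2\sigma$, and (9) follows.

By (9) and (G1), for every $t\ge0$,
$$1\le C\sum_{g\in G}\sum_{h\in\mathcal P}e^{-\delta|g|}e^{-\delta|h|}\,\mathbf 1\big[\,|g|-\sigma\le t\le|g|+|h|+3\sigma\,\big].$$
Integrating over $t\in[0,T]$ gives $T\le C'\,U(T+\sigma)\,m(T)$. Replacing $T$ by $T-\sigma$ and using monotonicity of $m$ proves Step 1.

**Step 2: $\sum_{h\in\mathcal P}e^{-\delta|h|}\,l_h/m(l_h)=\infty$.**

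The two monotonicity properties of $m$ give
$$\frac{\min(l,T)}{m(T)}\le\frac{l}{m(l)}\qquad\text{for all }l,T>0 .$$
By the definition of $m$,
$$\sum_{h\in\mathcal P}e^{-\delta|h|}\,\frac{\min(l_h,T)}{m(T)}=1 .$$
Each term tends to zero as $T\to\infty$. If the series in Step 2 converged, dominated convergence would give $0=1$.

**Step 3: conclusion.**

Fix $\kappa\ge1$. Exchanging the order of summation gives
$$\sum_{\zeta\in Z}\Sigma(\zeta,\kappa)=\sum_{h\in\mathcal P}e^{-\delta|h|}\,U\!\Big(\frac{|h|}{2\kappa}\Big).$$
By Step 1, $U(|h|/2\kappa)\ge c_\kappa\,l_h/m(l_h)$ for all but finitely many $h$. By Step 2 the sum diverges.

The set $Z$ is finite and $\Sigma(\zeta,\kappa)$ is nonincreasing in $\kappa$. So a single $\zeta$ has $\Sigma(\zeta,\kappa)=\infty$ for all $\kappa>0$. By (G3), $\dim_H\mu=0$, and by (G4), $\mu$ is not exact dimensional. ∎
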